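\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sg}{\mathbb{S}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\HJ}{\mathsf{HJ}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Combinatorial Subspaces of Dimension $\Omega(\log\log n)$\\ in Dense Subsets of $[3]^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a set $A\subseteq[3]^n$ of density $\delta$ contains a combinatorial subspace of dimension $d$ once $\log n\ge(2^d\log(2/\delta))^C$. Thus quasipolynomial density suffices, with an exponent that does not depend on $d$, and constant density forces dimension $\Omega(\log\log n)$. The $3^d$ points can be taken to have distinct letter counts, and for such subspaces the bound is optimal up to the value of $C$. This strengthens the bound $\delta\ge(\log\log\log\log n)^{-c}$ for $d=1$ of [Bhangale, Khot, Liu, Minzer, 2024]. We also obtain $\HJ(4,r)\le2^{2^{O(r)}}$.
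\end{abstract}

\section{Introduction}

Write $[k]=\{0,\dots,k-1\}$. A \emph{combinatorial subspace} of dimension $d$ in $[k]^n$ is formed by choosing $d$ disjoint nonempty \emph{wildcard sets} of coordinates, fixing a letter in every other coordinate, and taking the $k^d$ words that are constant on each wildcard set. For $d=1$ this is a \emph{combinatorial line}. By the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{FK91}, a set of density $\delta$ contains such a subspace when $n$ is large in terms of $k$, $d$ and $\delta$. The first bounds came from the Polymath project \cite{Pol12}, and a recent preprint of Shelah \cite{She26} addresses primitive recursive bounds for all $k$.

For $k=3$, Bhangale, Khot, Liu and Minzer \cite{BKLM24} showed that density $\Omega((\log\log\log\log n)^{-c})$ forces a line. Through the usual product argument, their theorem finds subspaces of dimension $\Omega(\log^*n)$ in sets of constant density. Over two letters, dimension $\Omega(\log\log n)$ is known \cite{GRS99}. Our main result reaches this order for three letters, together with a quasipolynomial dependence on the density. Call a subspace \emph{proper} if no two of its points have the same letter counts.

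\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for all $d\ge1$ and $0<\delta\le1$. If
\[ \log n\ge\big(2^d\log(2/\delta)\big)^C, \]
then every $A\subseteq[3]^n$ with $|A|\ge\delta3^n$ contains a proper combinatorial subspace of dimension $d$.
\end{theorem}

Equivalently, density $2\exp(-2^{-d}(\log n)^{1/C})$ suffices. The uniformity in $d$ does not come from iterating the case $d=1$. Even a quasipolynomial \emph{count} of lines would raise $\log(1/\delta)$ to a power at each step, and would stop at dimension $O(\log\log\log n)$.

The shape of the bound is the correct one in both parameters.

\begin{proposition}\label{prop:lower}
If $\delta\le1/4$ and $(d+2)\log(n+1)<(3^d-2)\log(1/(2\delta))$, then some subset of $[3]^n$ of density at least $\delta$ contains no proper subspace of dimension $d$.
\end{proposition}
\begin{proof}
Group the words by their letter counts, and keep each group independently with probability $2\delta$. The resulting set has density at least $\delta$ with probability at least $\delta\ge(2\delta)^2$. The groups met by a subspace are determined by the wildcard sizes and the numbers of fixed $1$'s and $2$'s. So a proper subspace survives with probability at most $(n+1)^{d+2}(2\delta)^{3^d}<(2\delta)^2$.
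\end{proof}

For $\delta\le1/4$, the threshold for proper subspaces is therefore $\log n=(2^d\log(1/\delta))^{\Theta(1)}$. At fixed density, the largest dimension that can be guaranteed for them is $\Theta(\log\log n)$.

\subsection{Connections to Other Problems}

Let $\HJ(k,r)$ be the least $n$ for which every $r$-coloring of $[k]^n$ has a monochromatic line. Shelah \cite{She88} gave primitive recursive bounds. Conlon \cite{Con22} proved $\HJ(3,r)\le2^{2^{O(r)}}$, and Mouhib \cite{Mou26} proved $\HJ(3,r)<r^{2^r}$. Theorem~\ref{thm:main} makes $\HJ(3,r)$ quasipolynomial. Its proof, combined with color focusing as in \cite{GS06,Con22}, extends the doubly exponential bound to four letters.

\begin{theorem}\label{thm:color}
There is an absolute constant $C$ such that $\HJ(4,r)\le2^{2^{Cr}}$ for all $r\ge1$.
\end{theorem}

Mapping a word to its letter counts transfers these results to grids. Theorem~\ref{thm:color} shows that a coloring of $\{0,\dots,n\}^3$ with $c\log\log n$ colors has a monochromatic corner $z,z+te_1,z+te_2,z+te_3$ with $t>0$. Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS25} obtained monochromatic corners with $c\log\log\log n$ colors. Theorem~\ref{thm:main}, applied after a random translation, shows that a dense subset of $\{1,\dots,n\}^2$ contains a sumset $z+\sum_{i\le d}t_i\{0,e_1,e_2\}$ of $3^d$ distinct points with $d=\Omega(\log\log n)$.

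\subsection{Connections to the Kelley--Meka Method}

Like \cite{BKLM24}, we follow Shkredov \cite{Shk06} in working relative to a pseudorandom rectangle, whose sides are the insensitive sets of \cite{Pol12}. The closest earlier argument is the quasipolynomial corners theorem for finite abelian groups \cite{JLLOS25}. We take from it the idea of sifting relative to a sparse majorant, and the need to track the third direction $u+v$. Sifting and the positivity of moments are due to Kelley and Meka \cite{KM23}, and in graph form to Kelley, Lovett and Meka \cite{KLM24}. Section~\ref{sec:sampler} adapts the almost-periodicity method of Croot and Sisask \cite{CS10}, Sanders \cite{San12} and Schoen and Sisask \cite{SS16}, including Chang's lemma \cite{Cha02}. Nested Bohr sets go back to Bourgain \cite{Bou99}.

The additive tools on this list need a group, and the cube does not supply one. We prove the versions we need from scratch. The inverse theorems used in \cite{BKLM24} play no role.

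\paragraph{What remains open.} We do not optimize $C$. There are line-free sets of density $\exp(-O(\sqrt{\log n}))$ \cite{Pol10}, and our exponent is far from $1/2$. Proposition~\ref{prop:lower} does not limit subspaces that are not proper. We also do not obtain a quasipolynomial density bound for $k\ge4$, where we have no substitute for Lemma~\ref{lem:positive}.

\subsection{Preliminaries}

All probability measures have finite support. A set is identified with its indicator function. For a real function $H$ on the square of a probability space $\Omega$, let
\[ \cut(H)=\max_{U,V\subseteq\Omega}\ \E_{\omega,\omega'}U(\omega)V(\omega')H(\omega,\omega'). \]
Allowing $U,V$ to take values in $[0,1]$ gives the same maximum. We use the following form of the sampling lemma of \cite{AFKK03}.

\begin{lemma}\label{lem:sample}
Let $|H|\le1$, let $\omega_1,\dots,\omega_m$ be independent samples, and put $\widehat H(s,t)=H(\omega_s,\omega_t)$. Then $\E\cut(\widehat H)\le\cut(H)+O(m^{-1/5})$.
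\end{lemma}
\begin{proof}
Let $q=\lfloor\sqrt m\rfloor$, and let $I\times J$ be optimal for $\widehat H$. Draw $q$ random indices and let $Q$ list those in $J$. Then $q^{-1}\sum_{t\in Q}\widehat H(s,t)$ estimates $\E_tJ(t)\widehat H(s,t)$ with mean error at most $q^{-1/2}$. So at a loss of $O(q^{-1/2})$ we may replace $I$ by the set of sample points in $U=\{\omega:\sum_{t\in Q}H(\omega,\omega_t)>0\}$, for some $Q$. Replace $J$ by a set $V$ in the same way.

There are at most $(m+1)^{2q}$ pairs of lists. Fix one and condition on the points it names. The sample mean of $U(\omega)V(\omega')H(\omega,\omega')$ then has expectation at most $\cut(H)+O(q/m)$, and each remaining point affects it by $O(1/m)$. By McDiarmid's inequality and a union bound, the expected largest deviation is $O(\sqrt{q\log m/m})$.
\end{proof}

\section{Proof Outline}

\subsection{Words as Pairs of Sums}

Let $\Sg=\mathbb Z_{\ge0}^N$, and write $|y|$ for the sum of the entries of $y$. A pair $(u,v)$ of $0/1$ vectors with disjoint supports encodes the word with $1$'s on $u$, $2$'s on $v$ and $0$'s elsewhere. In this way $[3]^N\subseteq\Sg^2$. For $A\subseteq\Sg^2$ define
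\[ \partial_yA=\{(u,v):(u,v),\ (u+y,v),\ (u,v+y)\in A\}. \]
If $A\subseteq[3]^N$ and $y_1,\dots,y_d\ne0$, then any point $(u,v)$ of $\partial_{y_d}\cdots\partial_{y_1}A$ gives a subspace in $A$ with wildcard sets $y_1,\dots,y_d$. These are automatically disjoint sets, because $(u+y_1+\dots+y_d,v)\in A$.

\subsection{Keeping Three Costs Apart}

We choose the $y_i$ one at a time. At each stage we have a rectangle $E_1\times E_2$ and an ambient product measure, and we record three things: the density $\alpha$ of the current set in the rectangle, the mass $\sigma$ of the rectangle, and the \emph{level} of the ambient measure. Passing from $A$ to $\partial_yA$ replaces $\alpha$ by $\alpha^4/40$. It replaces $\sigma$ by $\sigma^2$ times a quasipolynomial factor that does not involve $\sigma$, and it raises the level by an additive amount. Hence the logarithms of all costs grow only exponentially in $d$.

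\subsection{Doing without Subtraction}

Our basic measures are random walks in $\Sg$ with widely separated lengths. No such measure is invariant under a fixed shift. However, the average of any one function is nearly unchanged by most shifts from a shorter walk. This is enough to construct approximate characters, and from them Bohr measures. Each character is extracted directly from the original walks, so the accuracy does not deteriorate during the iteration.

Where a proof in a group would subtract a variable $a$, we sample a large \emph{pool} $a_1,\dots,a_m$ and add all of its members except one. Statements about the pool are returned to the original measure by Lemma~\ref{lem:sample}.

\subsection{Choosing Parameters}

Let $\eps$ be a small absolute constant, and let $L$ be an integer that is large in terms of $\eps$. In the end $L$ will be about $4^d\log(2/\delta)$. Put
\[ \ell=L^2,\quad T=L^{30},\quad \eta=e^{-T^{16}},\quad m=\lfloor\eta^{-1/2}\rfloor,\quad K=e^{T^{32}},\quad R=\lceil e^{T^{33}}\rceil. \]
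Masses of rectangles will stay above $e^{-L^8}$, and levels will lie in $\{0,\dots,T\}$. The value of $N$ matters only in Section~\ref{sec:uniform}.

A quantity is \emph{tiny} if it is $O(\eta^c)$ and \emph{negligible} if it is $O(R^{-c})$, for some absolute $c>0$. A tiny quantity stays tiny when multiplied by $\exp(O(T^{15}))$. A negligible one stays negligible when multiplied by $K^{O(1)}$. For numbers or random variables, $X\approx Y$ means that $\E|X-Y|$ is tiny.

Implied constants may depend on $\eps$, except in expressions such as $O(\sqrt\eps)$ that display it. The symbol $o(1)$ refers to $L\to\infty$. The symbol $o_\eps(1)$ denotes a quantity that becomes arbitrarily small when $\eps$ is taken small and then $L$ large.

\section{Bohr Measures for a Random Walk}

\subsection{Moving between Measures}

Say that $\mu$ \emph{absorbs} $\nu$ with error $\theta$ if $\|\mu*\nu-\mu\|_1\le\theta$. Translates of $\mu$ then absorb $\nu$ too, and errors add when several measures are absorbed in turn.

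\begin{lemma}\label{lem:insert}
If $\mu$ absorbs $\nu$ with error $\theta\in(0,1]$ and $|F|\le1$, then
\[ \E_{y\sim\nu}\Big|\E_{x\sim\mu}F(x+y)-\E_{x\sim\mu}F(x)\Big|=O(\theta^{1/3}). \]
\end{lemma}
\begin{proof}
Let $q=\lceil\theta^{-2/3}\rceil$ and $Z=F(x+y_1+\dots+y_q)$, with independent $y_i\sim\nu$. For every $y_1$, the mean $\E[Z\mid y_1]$ is within $q\theta$ of $\E_xF(x+y_1)$. Also $\E Z$ is within $q\theta$ of $\E_xF(x)$. Mean-zero functions of different $y_i$ are orthogonal, so Bessel's inequality and symmetry show that $\E[Z\mid y_1]$ has variance at most $1/q$.
\end{proof}

We refer to this as \emph{inserting} $y$ into the average over $x$, or \emph{removing} it. The function $F$ may depend on further variables that are independent of $x$ and $y$. The lemma also shows that $\mu$ absorbs any probability measure $\nu'\le B\nu$ with error $O(B\theta^{1/3})$.

A \emph{step} is a uniformly random standard basis vector of $\Sg$. For $0\le j\le T$ put $R_j=R^{T+1-j}$. Let $\lambda_j$ be the law of a sum of independent steps whose number is uniform in $\{1,\dots,R_j\}$. Comparing lengths shows that $\lambda_j$ absorbs $\lambda_{j'}$ with error $2/R$ for $j'>j$. Hence $\lambda_j$ absorbs, with negligible error, any sum of $K^{O(1)}$ independent variables each of which has law at most $K\lambda_{j'}$ for some $j'>j$.

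\subsection{Approximate Characters}

\begin{definition}
A function $\gamma:\Sg\to\{z\in\mathbb C:|z|=1\}$ is a \emph{character from level $j$} if for all $j\le i<i'\le T$,
\[ \E_{x\sim\lambda_i,\,y\sim\lambda_{i'}}|\gamma(x+y)-\gamma(x)\gamma(y)|\le R^{-c_0}. \]
Here $c_0>0$ is an absolute constant, small enough for the proof of Lemma~\ref{lem:eigen}.
\end{definition}

We build characters from the eigenspaces of a compact operator, as in the classical construction of the Kronecker factor. This requires diagonalizing almost commuting matrices with a loss polynomial in their size.

\begin{lemma}\label{lem:diag}
Let $X,X'$ be independent copies of a random Hermitian $D\times D$ matrix, with $\E\|[X,X']\|\le\theta^2$ in operator norm. Then in some fixed orthonormal basis, the expected distance from $X$ to the diagonal matrices is at most $4D^4\theta$.
\end{lemma}
\begin{proof}
We refine an orthogonal decomposition of $\mathbb C^D$, starting from one block. Write $X=\bar X+Y$, where $\bar X$ is block diagonal and $Y$ vanishes on the diagonal blocks. Each split will increase $\E\|Y\|$ by at most $\theta/D$, so $\E\|Y\|\le\theta$ throughout. The commutator $[\bar X,\bar X']$ is the block diagonal part of $[X,X']-[Y,Y']$. Therefore $\E\|[\bar X,\bar X']\|\le3\theta^2$.

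For a given block, let $s(X)$ be the difference between the extreme eigenvalues of $\bar X$ on it. If $\E s(X)>3D^3\theta$, then some outcome $X_0$ has $s(X_0)>0$ and $\E_X\|[\bar X_0,\bar X]\|\le s(X_0)\theta/D^3$. The spectrum of $\bar X_0$ on the block has a gap of length at least $s(X_0)/D$, and we split the block there. In an eigenbasis of $\bar X_0$, each entry of $\bar X$ across the gap is at most $D/s(X_0)$ times the corresponding entry of the commutator, in absolute value. Comparing Hilbert--Schmidt norms, the newly discarded part has expected norm at most $D^{3/2}\theta/D^3\le\theta/D$.

When no block can be split, $\bar X$ is on average within $3D^4\theta$ of a matrix that is scalar on each block.
\end{proof}

\begin{lemma}\label{lem:eigen}
Let $|g|,|h|\le K^2$ and $\Phi(x)=\E_{x'\sim\lambda_{j+1}}g(x+x')h(x')$, where $j+2\le T$. There are $K^{O(1)}$ functions $e_l$ on $\Sg$, bounded by $K^{O(1)}$ and orthonormal in $L^2(\lambda_j)$, and characters $\gamma_l$ from level $j+2$, such that:
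\begin{enumerate}
\item $\Phi$ is within $1/K$ of the span of the $e_l$ in $L^2(\lambda_j)$.
\item $\E_{x\sim\lambda_j,\,y\sim\lambda_i}|e_l(x+y)-\gamma_l(y)e_l(x)|$ is negligible for every $i\ge j+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $y$ from the uniform mixture of the $\lambda_i$ with $i\ge j+2$. Errors for a single $\lambda_i$ are at most $T$ times larger. Write $\simeq$ when a difference has negligible expected norm.

Let $G_y:L^2(\lambda_{j+1})\to L^2(\lambda_j)$ have kernel $g(x+x'+y)$, and let $G=G_0$. The kernel of $G_y^*G_y$ is an average over $x$ from which $y$ can be removed. The same holds for $G_yG_y^*$ with the average over $x'$. Hence
\begin{equation}\label{eq:intertwine}
GG^*G_y\simeq G_yG_y^*G_y\simeq G_yG^*G.
\end{equation}
The trace of $GG^*$ is at most $K^4$, so some $\vartheta\in[K^{-7},2K^{-7}]$ has distance at least $K^{-19}$ from its spectrum. Let $\mathcal H$ be the span of the eigenvectors with eigenvalue above $\vartheta$. Its dimension is at most $K^{11}$, and $\Phi=Gh$ is within $\sqrt\vartheta K^2\le1/K$ of it.

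Each $e\in\mathcal H$ equals $Ge'$ for a unique $e'\in G^*\mathcal H$. The formula $e(x)=\E_{x'}g(x+x')e'(x')$ extends $e$ to $\Sg$, with $|e|\le K^{O(1)}\|e\|_2$ and $e(\cdot+y)=G_ye'$. If $e$ is a unit eigenvector with eigenvalue $s>\vartheta$, then \eqref{eq:intertwine} gives $(GG^*-s)e(\cdot+y)\simeq0$. By the spectral gap,
\[ e(\cdot+y)\simeq\pi(y)e, \]
where $\pi(y)e$ is the projection of $e(\cdot+y)$ to $\mathcal H$. By linearity this holds uniformly over unit vectors of $\mathcal H$.

Removing $y$ from inner products gives $\pi(y)^*\pi(y)\simeq\mathrm{Id}$. For an independent copy $y'$, absorption gives
\[ \pi(y')\pi(y)e\simeq e(\cdot+y+y')\simeq\pi(y)\pi(y')e. \]
So $\pi(y)$ almost commutes with $\pi(y')$, and by near unitarity also with $\pi(y')^*$. Apply Lemma~\ref{lem:diag} to a random choice between $\pi(y)+\pi(y)^*$ and $\sqrt{-1}(\pi(y)-\pi(y)^*)$. This yields an orthonormal basis $(e_l)$ with $\pi(y)e_l\simeq\gamma_l(y)e_l$, and near unitarity lets us take $|\gamma_l|=1$. Item 2 follows.

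Finally, let $y\sim\lambda_i$ and $y'\sim\lambda_{i'}$ with $j+2\le i<i'$. The law of $y+y'$ is negligibly far from $\lambda_i$. Hence $\gamma_l(y+y')e_l\simeq e_l(\cdot+y+y')\simeq\gamma_l(y)\gamma_l(y')e_l$. No earlier character was used in this argument, so it fixes an absolute value of $c_0$.
\end{proof}

\subsection{Bohr Measures}

\begin{definition}
A \emph{frame} of level $j$ is a pair $(\Gamma,j)$, where $\Gamma$ is a set of at most $jT^{13}$ characters from level $j-1$. A frame $(\Gamma',j')$ \emph{extends} it if $\Gamma'\supseteq\Gamma$ and $j'>j$. Put $\Delta_\Gamma(x)=\max_{\gamma\in\Gamma}|\gamma(x)-1|$, with $\Delta_\emptyset=0$. The \emph{Bohr measure} of the frame is the probability measure $\beta(\Gamma,j)=w\lambda_j$, where $w$ is proportional to $\exp(-\eta^{-2j}\Delta_\Gamma)$.
\end{definition}

\begin{lemma}\label{lem:bohr}
Let $\beta=\beta(\Gamma,j)=w\lambda_j$.
\begin{enumerate}
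\item We have $w\le K$ and $\E_\beta\Delta_\Gamma\le\eta^{2j}\log K$.
\item If $\beta'$ is the Bohr measure of an extension, then $\E_{x\sim\lambda_j,\,y\sim\beta'}|w(x+y)-w(x)|\le\eta/2$, and $\beta$ absorbs $\beta'$ with error $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $t=\eta^{-2j}$. For item 1 we may assume $\Gamma\ne\emptyset$. Cut the circle into at most $8t$ arcs of length at most $1/t$. The values of the characters then divide $\Sg$ into at most $Q=(8t)^{|\Gamma|}\le\exp(3T^{31})$ cells.

Start at $x_0\sim\lambda_{j-1}$ and take $R_j$ further steps, visiting $x_1,\dots,x_{R_j}$. Two independent uniform times $s,s'$ give points in the same cell with probability at least $1/Q$. With probability at least $1/(3Q)$ we have in addition $s<s'$. On the event $s<s'$, the law of $x_s$ and $y=x_{s'}-x_s$ is dominated by $(\lambda_{j-1}*\lambda_j)\times\lambda_j$. So outside a negligible event, $|\gamma(x_s+y)-\gamma(x_s)\gamma(y)|\le1/t$ for all $\gamma\in\Gamma$. It follows that $\lambda_j(\Delta_\Gamma\le2/t)\ge1/(4Q)$. Thus $Z=\E_{\lambda_j}e^{-t\Delta_\Gamma}\ge1/K$, and $w\le K$. Nonnegativity of relative entropy gives $0\le\E_\beta\log w=\log(1/Z)-t\E_\beta\Delta_\Gamma$, which is the second bound.

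For item 2, use
\[ |w(x+y)-w(x)|\le t\,\big(w(x+y)+w(x)\big)\,|\Delta_\Gamma(x+y)-\Delta_\Gamma(x)|. \]
The last factor is at most $\Delta_\Gamma(y)$ plus a term of negligible mean. Also $\E_xw(x+y)$ is negligibly far from $1$ on average over $y$. So the expectation is at most $2t\E_{\beta'}\Delta_\Gamma\le2\eta^2\log K$ plus a negligible term, which is below $\eta/2$. For $|F|\le1$, the mean $\E w(x)F(x+y)$ is now within $\eta/2$ of $\E(wF)(x+y)$, and the latter is negligibly far from $\E_\beta F$.
\end{proof}

The last lemma of this section turns a correlation along the fibers of $(a,x)\mapsto a+x$ into a function of the sum.

\begin{lemma}\label{lem:fiber}
Let $x\sim\beta(\Gamma,j)$ and $a,a'\sim\beta(\Gamma,j+1)$ be independent. To every $g:\Sg^2\to[0,1]$ one can assign $\bar g:\Sg\to[0,1]$ so that, for all such $g,g'$ and all $h:\Sg\to[0,1]$,
\[ \E g(a,x+a')g'(a',x+a)\approx\E\bar g(x)\bar g'(x),\qquad \E g(a,x)h(a+x)\approx\E\bar g(x)h(x). \]
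\end{lemma}
\begin{proof}
Let $w,w'$ be the weights of the two Bohr measures, and let $z=x+a+a'$. By Lemma~\ref{lem:bohr}, the first average differs by a tiny amount from
\[ \E w(z)\,w'(a)g(a,z-a)\,w'(a')g'(a',z-a'), \]
where now $x\sim\lambda_j$ and $a,a'\sim\lambda_{j+1}$. Up to a negligible error, $(z,a,a')$ can be generated as follows. Draw $z\sim\lambda_j$ and choose two random disjoint sets of $R_{j+1}$ of its steps. Let $a$ and $a'$ be the sums of random subsets of these two sets, of independent uniform sizes in $\{1,\dots,R_{j+1}\}$.

The nontrivial normalized eigenvalues of the disjointness graph on the $R_{j+1}$-subsets of a $|z|$-set have modulus at most $R_{j+1}/(|z|-R_{j+1})$ \cite{Lov79}. This is $O(R^{-1/2})$ except with probability $O(R^{-1/2})$. So the average is negligibly far from $\E w(z)\bar g(z)\bar g'(z)$, where $\bar g(z)=\E[w'(a)g(a,z-a)\mid z]$. The second identity follows in the same way, without the eigenvalue bound.

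Finally, $0\le\bar g\le\E[w'(a)\mid z]$. The eigenvalue bound shows that this conditional mean is negligibly far from $1$ in $L^2(\lambda_j)$. So we may truncate $\bar g$ at $1$.
\end{proof}

\section{Inductive Structure}

\begin{definition}[Structure]
A \emph{structure} at a frame $(\Gamma,j)$ consists of sets $E_1,E_2\subseteq\Sg$ and measures $\mu_1,\mu_2$. Each $\mu_i$ is a translate of the Bohr measure of a frame that equals $(\Gamma,j)$ or is extended by it. The \emph{mass} is $\sigma=\mu_1(E_1)\mu_2(E_2)>0$. We write $\phi_i=E_i/\mu_i(E_i)$.
\end{definition}

For $A\subseteq\Sg^2$ and $\psi:\Sg\to\mathbb R$, put
\[ W_\psi(u,v)=2A(u,v)\psi(u+v)-\psi(u+v)^2, \]
and note that $W_\psi\le A$. With $u\sim\mu_1$ and $v\sim\mu_2$, the \emph{density} and \emph{energy} of $A$ in the structure are
\[ \alpha=\E\phi_1(u)\phi_2(v)A(u,v),\qquad\tau=\max_\psi\E\phi_1(u)\phi_2(v)W_\psi(u,v). \]
The maximum is attained when $\psi\in[0,1]$ is the conditional density of $A$ in the rectangle, given $u+v$. For this $\psi$,
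\begin{equation}\label{eq:energy}
\tau=\E\phi_1\phi_2A\psi=\E\phi_1\phi_2\psi^2.
\end{equation}
In such products the arguments of $\phi_1,\phi_2,\psi$ are always the first coordinate, the second coordinate and their sum. Clearly $\alpha^2\le\tau\le1$.

\begin{definition}[Spread]
A structure at $(\Gamma,j)$, with $j\le T-10$, is \emph{spread} if $\E_{x\sim\beta}\phi_i(u+x)\le1+\eps$ for $i=1,2$, for every $u\in\Sg$, and for the Bohr measure $\beta$ of every extension of level at most $j+10$.
\end{definition}

In the next two sections we fix a spread structure at $(\Gamma,j)$ of mass $\sigma\ge e^{-L^8}$, and we write $\beta_l=\beta(\Gamma,j+l)$.

\section{Spread Sets Are Samplers}\label{sec:sampler}

\begin{theorem}\label{thm:sampler}
Let $i,l\in\{1,2\}$, $u\in\Sg$ and $g:\Sg\to[0,e^T]$. Then
\[ \Pr_{a\sim\beta_{l+1}}\Big[\E_{x\sim\beta_l}\phi_i(u+x)g(x+a)>(1+10\eps)\big(\E_{\beta_l}g+e^{-T}\big)\Big]\le e^{-T}. \]
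\end{theorem}
\begin{proof}
We treat $l=1$; for $l=2$, raise every level by one. Put $\phi=\phi_i(u+\cdot)$. Replace $g$ by the multiple of $g+e^{-T}$ with $\E_{\beta_1}g=1$, and set $G(a)=\E_{x\sim\beta_1}\phi(x)g(x+a)$. Then $\|\phi\|_\infty\|g\|_\infty\le e^{3T}$. Suppose that $G>1+10\eps$ with $\beta_2$-probability greater than $e^{-T}$. Let $S=\{G>1+8\eps\}$.

\paragraph{Step 1: sifting.} For $p=\lceil T/\eps\rceil$,
\[ \E_{\beta_2}G^p\cdot(S-1+\eps)\ge\eps e^{-T}(1+10\eps)^p-(1+8\eps)^p\ge2. \]
Sample $m$ pairs $(a_s,a_s')\sim\beta_2\times\beta_3$, and put $\Sigma=\sum_ta_t'$. Inserting $\Sigma-a_t'$ gives
\[ G(a_s+a_t')\approx\E_x\phi(x+\Sigma-a_t')\,g(x+\Sigma+a_s). \]
The $p$th power of the right side is $e^{3pT}$ times an average of products $U(s)V(t)$ with $0\le U,V\le1$. Since $\beta_2$ absorbs $\beta_3$, the matrix $S(a_s+a_t')-1+\eps$ has expected $\cut$ value at least $e^{-3pT}$. Put $q=T^3$. By Lemma~\ref{lem:sample}, there are probability densities $\rho,\rho'\le e^q$ with respect to $\beta_2,\beta_3$ such that
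\[ \E_{a\sim\beta_2,\,a'\sim\beta_3}\rho(a)\rho'(a')S(a+a')\ge1-\eps. \]
Define $F(z)=\E_a\rho(a)S(a+z)$ and $Q(z)=\E_{a'}\rho'(a')F(a'+z)$. Then $Q(0)\ge1-\eps$.

\paragraph{Step 2: almost periods.} Let $\|\cdot\|$ be the norm of $L^q(\beta_3)$, and put $\kappa=\eps/(12q)$. Call $y$ an \emph{almost period} if $\|F(\cdot+y)-F\|\le\kappa$. By the Marcinkiewicz--Zygmund inequality there is $h=O(q/\kappa^2)$ such that any average of $[0,1]$-valued functions is, with probability at least $1/2$, within $\kappa/4$ of the mean of $h$ independent samples. Let $M=\lceil2(2e^q)^h\rceil=\exp(O(T^{12}))$, and let $0=z_0,z_1,\dots,z_M$ be a random walk with increments from $\beta_4$. Inserting $z_M-z_s$ gives
\[ F(a'+z_s)\approx\E_a\rho(a+z_M-z_s)\,S(a+z_M+a'),\qquad\E_a\rho(a+z_M-z_s)\approx1. \]
So with probability $1-o(1)$, each $F(\cdot+z_s)$ is within $\kappa/10$ of an average of the \emph{same} functions $S(a+z_M+\cdot)$, under a probability density at most $2e^q$. A tuple drawn from $\beta_2^h$ approximates any one of these averages with probability at least $\frac12(2e^q)^{-h}\ge1/M$. Some tuple therefore serves two indices $s<s'$, and $\|F(\cdot+z_s)-F(\cdot+z_{s'})\|\le0.7\kappa$.

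With probability $1-o(1)$ we can remove $z_s$ from the $q$th power of this norm at a tiny cost, for all pairs $s<s'$ at once. Then $z_{s'}-z_s$ is an almost period. Hence there is a fixed $J\in\{1,\dots,M\}$ such that the event $\mathcal E$ that a sum $y$ of $J$ samples from $\beta_4$ is an almost period has probability at least $1/(2M^2)$.

Let $z$ be the sum of $2q$ independent copies of $y$, each conditioned on $\mathcal E$. The whole conditioning has probability $\exp(-O(T^{15}))$, so tiny errors stay tiny and $\beta_3$ absorbs the partial sums. Telescoping gives $\E\|F(\cdot+z)-F\|\le4q\kappa$. Since $\|\rho'\|_{q/(q-1)}\le e$, H\"older's inequality yields
\begin{equation}\label{eq:Qz}
\E Q(z)\ge1-2\eps.
\end{equation}

\paragraph{Step 3: a Bohr measure of almost periods.} Let $w,w'$ be the weights of $\beta_2,\beta_3$. Apply Lemma~\ref{lem:eigen} at level $j+2$ to
\[ \Phi(a)=\E_{a'\sim\lambda_{j+3}}(S\sqrt w)(a+a')\,(\rho'w')(a'). \]
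We have $\|\Phi\|_2\le2$ and $\|\rho\sqrt w\|_2\le e^q$ in $L^2(\lambda_{j+2})$. Let $\zeta$ be a sum of at most $\exp(T^{13})$ independent samples from Bohr measures of extensions of level at least $j+4$. Write $\gamma[\zeta]$ for the product of the values of $\gamma$ on its summands. By Lemma~\ref{lem:bohr}, used once for each summand, we may replace $w(a)$ by $\sqrt{w(a)w(a+a'+\zeta)}$ in $Q(\zeta)$. Next expand $\Phi$ in the $e_l$, and use item 2 of Lemma~\ref{lem:eigen} once for each summand. This gives
\begin{equation}\label{eq:expand}
Q(\zeta)\approx\E_{a\sim\lambda_{j+2}}(\rho\sqrt w)(a)\Phi(a+\zeta)\approx\sum_lc_l\gamma_l[\zeta],\qquad\sum_l|c_l|\le2e^q,
\end{equation}
where $c_l=\ip\Phi{e_l}\E[\rho\sqrt w\,e_l]$ and the last bound is Bessel's inequality with Cauchy--Schwarz.

Call $\gamma_l$ \emph{large} if $|\E[\gamma_l[y]\mid\mathcal E]|\ge1/2$. Put $D=T^{13}$. Call a family of characters \emph{dissociated} if every product of its members with exponents in $\{-1,0,1\}$, not all zero, has $\beta_4$-mean of modulus at most $3^{-D}$. The mean of the corresponding product of the $\gamma[y]$ is the $J$th power of this mean, so it obeys the same bound.

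Suppose that $D$ large characters were dissociated. Choose phases so that the real parts $Z_1,\dots,Z_D$ of the rotated $\gamma[y]$ satisfy $\E[Z_s\mid\mathcal E]\ge1/2$. Expand the product below to get the first inequality, and use Jensen's inequality with $\log(1+Z_s/4)\ge Z_s/4-1/16$ to get the second:
\[ 2\ge\E\prod_s(1+Z_s/4)\ge\Pr[\mathcal E]\,e^{D/16}. \]
This is false, because $\log M=O(T^{12})$. So a maximal dissociated family of large characters has fewer than $D$ members. Add them to $\Gamma$ to obtain $\Gamma'$, and let $b\sim\beta(\Gamma',j+5)$.

We claim that $\gamma(b)\approx1$ for every large $\gamma$. For members of the family this follows from Lemma~\ref{lem:bohr}. For any other large $\gamma$, maximality gives a product $\chi$ of $\gamma$ with members of the family and their conjugates such that $|\E_{\beta_4}\chi|>3^{-D}$. Now
\[ \chi(b)\E_{\beta_4}\chi\approx\E_{x\sim\beta_4}\chi(x+b)\approx\E_{\beta_4}\chi. \]
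Hence $\chi(b)\approx1$, which proves the claim.

Apply \eqref{eq:expand} to $z$ and to $z+b$. The large characters contribute a tiny amount to $\E Q(z+b)-\E Q(z)$. The others contribute at most $4e^q2^{-2q}=o(1)$ in absolute value. By \eqref{eq:Qz}, $\E Q(z+b)\ge1-3\eps$.

\paragraph{Step 4: the contradiction.} Put $z_*=a+a'+z$, with $a\sim\rho\beta_2$ and $a'\sim\rho'\beta_3$. Then $\E G(z_*+b)\ge(1-3\eps)(1+8\eps)\ge1+4\eps$. Let $b'\sim\beta(\Gamma',j+6)$. Insert $b'$ into the average over $x$, and then remove it from the average over $b$:
\[ \E G(z_*+b)\approx\E\phi(x+b')g(x+z_*+b+b')\approx\E\phi(x+b')g(x+z_*+b). \]
Since the structure is spread, the right side is at most $(1+\eps)\E g(x+z_*+b)\approx1+\eps$. This is a contradiction.
\end{proof}

We record one consequence. If $u\sim\mu_i$ and $u'\sim\mu_{i'}$ are independent and $l\in\{1,2\}$, then
\begin{equation}\label{eq:pair}
\Pr\Big[\E_{x\sim\beta_l}\phi_i(u+x)\phi_{i'}(u'+x)>1+12\eps\Big]\le2e^{-T}.
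\end{equation}
To see this, replace $u'$ by $u'+a$ with $a\sim\beta_{l+1}$, and take $g=\phi_{i'}(u'+\cdot)$, whose mean is at most $1+\eps$.

\section{Density Increment}

This section proves the following dichotomy for the spread structure fixed above. The loss of mass in Case 1 does not depend on $\sigma$, and neither does the density in Case 2.

\begin{theorem}\label{thm:incr}
Let $A\subseteq\Sg^2$ have energy $\tau\ge e^{-L}$. Then one of the following holds.

\noindent\textbf{(Case 1)} In some structure at $(\Gamma,j+3)$ of mass at least $\sigma e^{-2L^5}$, the energy of $A$ exceeds $(1+\eps)\tau$.

\noindent\textbf{(Case 2)} There are $y$ with $R^{-1/2}R_{j+1}<|y|\le R_{j+1}$, and a structure at $(\Gamma,j+1)$ of mass at least $\sigma^2\tau^2/30$, in which $\partial_yA$ has density at least $\tau^2/30$.
\end{theorem}

\subsection{Two Lemmas on Gram Matrices}

The first lemma is the positivity argument of \cite{KM23,KLM24}.

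\begin{lemma}\label{lem:positive}
Fix $0<\theta\le10^{-3}$ and let $L$ be large. Let $f,g$ be independent random vectors in a real Hilbert space, with independent copies $f',g'$, and let $\xi$ be a unit vector. If $\|\ip f{f'}\|_\ell$ and $\|\ip g{g'}\|_\ell$ are at most $1+\theta$, then
\[ \Pr\big[\ip f\xi\ge1-\theta,\ \ip g\xi\ge1-\theta,\ \ip fg<1-500\theta\big]\le e^{-4L}. \]
\end{lemma}
\begin{proof}
Put $\tilde f=f/\ip f\xi-\xi$ if $\ip f\xi\ge1-\theta$, and $\tilde f=0$ otherwise. Define $\tilde g$ likewise. All moments of $Z=\ip{\tilde f}{\tilde f'}$ are nonnegative, since $\E Z^i=\|\E\tilde f^{\otimes i}\|^2$. Also $|1+Z|\le\max(1,|\ip f{f'}|/(1-\theta)^2)$. With $p=4L$ and $p'=\lceil p/\theta\rceil\le\ell$,
\[ \theta^{-p}\E Z^p\le\binom{p'}p\E Z^p\le\E(1+Z)^{p'}\le e^{5p}. \]
The same holds for $g$, so $\E\ip{\tilde f}{\tilde g}^p=\ip{\E\tilde f^{\otimes p}}{\E\tilde g^{\otimes p}}\le(e^5\theta)^p$. Thus $|\ip{\tilde f}{\tilde g}|\le e^6\theta$ except with probability $e^{-p}$. When the first two conditions of the event hold, $\ip fg=\ip f\xi\ip g\xi(1+\ip{\tilde f}{\tilde g})$, and the lemma follows.
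\end{proof}

The second is a version of the relative sifting theorem of \cite{JLLOS25}, which we prove by sampling. Here $|I'|$ denotes the measure of $I'$.

\begin{lemma}\label{lem:sift}
Let $I,Z$ be probability spaces, let $0\le r\le\nu\le e^{L^8}$ on $I\times Z$, and put $G(s,t)=\E_zr(s,z)r(t,z)$. Let $q=L^{16}$ and $\tau'\ge e^{-L}$. Suppose that:
\begin{enumerate}
\item The function $\E_z\prod_{l\le q}\nu(s_l,z)$ has norm at most $3^q$ in $L^{2\ell}(I^q)$.
\item The mean of $G$ on $I_1\times I_2$ is at most $\tau'$ whenever $|I_1|,|I_2|\ge e^{-L^4}$.
\end{enumerate}
Then $\|G\|_\ell\le(1+\eps)\tau'$.
\end{lemma}
\begin{proof}
Suppose that $\Lambda=\E G^\ell>((1+\eps)\tau')^\ell$. For $\mathbf z\in Z^\ell$ put $\Phi(\mathbf z)=\E_s\prod_ir(s,z_i)$, so that $\E\Phi^2=\Lambda$. Draw $\mathbf z$ with density $\Phi^2/\Lambda$. Let $\rho$ be the measure on $I$ with density $\prod_ir(s,z_i)/\Phi(\mathbf z)$.

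Call $s,t$ \emph{adjacent} if $G(s,t)\ge(1+\eps/2)\tau'$. Averaged over $\mathbf z$, two independent samples from $\rho$ have joint density $G^\ell/\Lambda$, so they are adjacent with probability $1-o(1)$. Similarly, $\Phi(\mathbf z)\ge(\tau')^{\ell/2}\ge e^{-L^3}$ with probability $1-o(1)$. Call such $\mathbf z$ typical.

Draw a tuple $\mathbf s$ of $L^5$ independent samples from $\rho$. We claim that for any set $I'$ defined in terms of $\mathbf s$ alone,
\begin{equation}\label{eq:large}
\Pr\big[\rho(I')\ge1/2\text{ and }|I'|<e^{-L^4}\big]=o(1).
\end{equation}
For a fixed $I'$, Cauchy--Schwarz and the first hypothesis give, under the product measure on $Z^\ell$,
\[ \E_{\mathbf z}\Big(\E_sI'(s)\prod_i\nu(s,z_i)\Big)^q=\E_{s_1,\dots,s_q}\prod_lI'(s_l)\Big(\E_z\prod_l\nu(s_l,z)\Big)^\ell\le|I'|^{q/2}3^{q\ell}. \]
For typical $\mathbf z$, the joint density of $(\mathbf z,\mathbf s)$ with respect to the product measure is at most $\exp(2L^{15})$. By H\"older's inequality, the expectation of $\rho(I')$ over the event that $\mathbf z$ is typical and $|I'|<e^{-L^4}$ is at most
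\[ e^{L^3}\exp(2L^{15}/q)\,3^\ell e^{-L^4/2}=o(1). \]
This proves \eqref{eq:large}.

Let $\kappa=\eps/20$. Let $I_1$ consist of the points adjacent to at least a $1-\kappa$ fraction of $\mathbf s$. Let $I_2$ consist of the points adjacent to at least a $1-6\kappa$ fraction of $I_1$. Both are defined by $\mathbf s$ alone. The following statements each hold with probability $1-o(1)$.

First, $\rho(I_1)\ge1/2$ by Markov's inequality, and so $|I_1|\ge e^{-L^4}$. Second, points whose neighborhood has $\rho$-measure below $1-2\kappa$ form at most a $\kappa$ fraction of $I_1$. This is because each of them enters $I_1$ with probability at most $\exp(-2\kappa^2L^5)$, by Hoeffding's inequality. A sample from $\rho$ is then nonadjacent to at most a $3\kappa$ fraction of $I_1$ on average. Hence $\rho(I_2)\ge1/2$, and so $|I_2|\ge e^{-L^4}$.

The mean of $G$ on $I_1\times I_2$ is at least $(1-6\kappa)(1+\eps/2)\tau'>\tau'$, contrary to the second hypothesis.
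\end{proof}

\subsection{Sampling a Pool}

From now on assume that Case 1 fails, and let $\psi$ be as in \eqref{eq:energy}. For all $u,v\in\Sg$, all $l,l'\in\{1,2,3\}$, all sets $U,V$ and all real functions $\psi'$, we then have
\begin{equation}\label{eq:noincr}
\E_{a\sim\beta_l,\,a'\sim\beta_{l'}}U(a)V(a')\,\big(\phi_1\phi_2\cdot(W_{\psi'}-(1+\eps)\tau)\big)(u+a,v+a')\le2e^{-L^5}.
\end{equation}
Indeed, if $\E U(a)\phi_1(u+a)$ and $\E V(a')\phi_2(v+a')$ are both at least $e^{-L^5}$, a positive left side would give Case 1. Otherwise use $W_{\psi'}\le1$ and spreadness.

Sample $u\sim\mu_1$, $v\sim\mu_2$ and a pool $a_1,\dots,a_m\sim\beta_2$ with sum $\Sigma$. For $x\sim\beta_1$ write $x_s=x+\Sigma-a_s$. Define vectors in $L^2(\beta_1)$ by
\begin{align*}
\nu_s(x)&=\phi_2(v+x_s),&r_s(x)&=A(u+a_s,v+x_s)\,\nu_s(x),&f&=\E_s\phi_1(u+a_s)\,r_s,\\
\nu_t'(x)&=\phi_1(u+x_t),&r_t'(x)&=A(u+x_t,v+a_t)\,\nu_t'(x),&f'&=\E_t\phi_2(v+a_t)\,r_t'.
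\end{align*}
For $s\ne t$, the inner product $\ip{r_s}{r_t'}$ is a weighted count of the ways to complete $(u+a_s,v+a_t)$ to a corner with two points of $A$. The next three lemmas verify the hypotheses needed to bound it from below.

\begin{lemma}\label{lem:majorant}
For $1\le q\le L^{16}$ and independent uniform indices $s_1,\dots,s_q$, we have $\E_x\prod_l\nu_{s_l}(x)\le(1+11\eps)^q$ except with probability $e^{-T/2}$. The same holds for $\nu'$.
\end{lemma}
\begin{proof}
The indices are distinct except with tiny probability, so take $s_l=l$. Let $\Sigma_i=a_1+\dots+a_i$ and $g_i(x)=\prod_{l\le i}\phi_2(v+x+\Sigma_i-a_l)$, with $g_0=1$. Removing the rest of the pool gives $\E_x\prod_l\nu_l(x)\approx\E_xg_q(x)$. Now $g_i(x)=\phi_2(v+\Sigma_{i-1}+x)\,g_{i-1}(x+a_i)$. By Theorem~\ref{thm:sampler}, $\E_xg_i\le(1+10\eps)(\E_xg_{i-1}+e^{-T})$ except with probability $e^{-T}$ over $a_i$. Iterate this bound.
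\end{proof}

\begin{lemma}\label{lem:cuts}
Each of the following matrices has expected $\cut$ value at most $e^{-L^5/3}$:
\begin{align*}
H_1(s,t)&=\phi_1(u+a_s)\phi_1(u+a_t)\big(\ip{r_s}{r_t}-(1+13\eps)\tau\big),\\
H_2(s,t)&=\phi_2(v+a_s)\phi_2(v+a_t)\big(\ip{r_s'}{r_t'}-(1+13\eps)\tau\big),\\
H_3(s,t)&=\phi_1(u+a_s)\phi_2(v+a_t)\big(W_\psi(u+a_s,v+a_t)-(1+\eps)\tau\big).
\end{align*}
\end{lemma}
\begin{proof}
For $H_3$, combine \eqref{eq:noincr} with Lemma~\ref{lem:sample}. By symmetry it remains to treat $H_1$. Fix $u,v$ and put $r(a,x)=A(u+a,v+x)\phi_2(v+x)$. For a set $U$, define
\[ g_U(a,x)=U(a)\phi_1(u+a)r(a,x),\qquad\kappa_U=\E_{a\sim\beta_2}U(a)\phi_1(u+a)+e^{-L^5/2}. \]
Lemma~\ref{lem:fiber}, after scaling, gives a function $\bar g_U\le e^{L^8}$. Apply \eqref{eq:noincr} with $(l,l')=(2,1)$, $V=\Sg$ and $\psi'(u+v+z)=h\bar g_U(z)$, where $h=((1+10\eps)\kappa_U)^{-1}$. The term linear in $\psi'$ is $2h\|\bar g_U\|^2$ up to a tiny error. By Theorem~\ref{thm:sampler} applied to $\bar g_U^2$, the subtracted quadratic term is at most $h\|\bar g_U\|^2+e^{-T/2}$. Using $\E_x\phi_2(v+x)\le1+\eps$, we get $h\|\bar g_U\|^2\le(1+\eps)^2\tau\kappa_U$. Hence
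\[ \|\bar g_U\|^2\le(1+13\eps)\tau\kappa_U^2. \]

Let $G(a,a')=\E_xr(a,x+a')r(a',x+a)$. By Lemma~\ref{lem:fiber} and Cauchy--Schwarz, for all $U,V$,
\[ \E U(a)V(a')\phi_1(u+a)\phi_1(u+a')G(a,a')\approx\ip{\bar g_U}{\bar g_V}\le(1+13\eps)\tau\kappa_U\kappa_V. \]
So the kernel $\phi_1(u+a)\phi_1(u+a')(G(a,a')-(1+13\eps)\tau)$ has $\cut$ value $O(e^{-L^5/2})$. For $s\ne t$, removing $\Sigma-a_s-a_t$ gives $\ip{r_s}{r_t}\approx G(a_s,a_t)$. The diagonal has tiny measure, and Lemma~\ref{lem:sample} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:direction}
There is a nonnegative $\xi\in L^2(\beta_1)$, depending on $u$, $v$ and the pool, such that both $2\ip f\xi-\|\xi\|^2$ and $2\ip{f'}\xi-\|\xi\|^2$ have expectation at least $(1-o_\eps(1))\tau$.
\end{lemma}
\begin{proof}
We take $\psi(u+v+x+\Sigma)$ and cut it off where $E_1$ or $E_2$ is locally sparse. Put
\[ b_1=\E_s\phi_1(u+a_s),\qquad b_2=\E_s\phi_2(v+x_s),\qquad b_{12}=\E_s\phi_1(u+a_s)\phi_2(v+x_s). \]
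By absorption, $\E b_i\approx1$. Expanding the square gives
\[ \E b_i^2\approx\E_{u'\sim\mu_i,\ a,a'\sim\beta_2}\phi_i(u'+a)\phi_i(u'+a')\le(1+\eps)^2. \]
Let $\tilde b_i$ be the value of $b_i$ when $(u,v)$ is replaced by $(u+z,v+z')$, with $z,z'\sim\beta_3$. Since $\beta_2$ absorbs $\beta_3$, the same expansion gives $\E b_i\tilde b_i\approx\E\tilde b_i^2\approx\E b_i^2$. Hence $\tilde b_i\approx b_i$.

Put $\theta=2\eps^{1/4}$. Let $\chi$ be $0$ below $1-\theta$, be $1$ above $1-\theta/2$, and be linear in between. Define
\[ B=\chi(b_1)\chi(b_2),\qquad\xi(x)=B\cdot\psi(u+v+x+\Sigma). \]
Chebyshev's inequality gives $\E(1-B)=O(\sqrt\eps)$.

To bound $\|\xi\|$, condition on the pool. The vectors $(\phi_1(u+a_s))_s$ and $(\phi_2(v+x_s))_s$ are then independent. For all but a $2e^{-T/4}$ fraction of pools, each has inner product with an independent copy of $L^\ell$ norm $1+O(\eps)$. For the first vector this follows from \eqref{eq:pair}, since a pool average is within a tiny error of its mean. For the second, the $\ell$th moment equals $\E_{s_1,\dots,s_\ell}(\E_{v,x}\prod_l\nu_{s_l}(x))^2$, and Lemma~\ref{lem:majorant} applies. In both cases the exceptional events are harmless, because the integrands are at most $\exp(2L^{10})$.

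Lemma~\ref{lem:positive}, with the constant unit vector, now shows that $B>0$ and $b_{12}<1-500\theta$ occur together with probability at most $2e^{-4L}$. The point $p=(u+a_s,v+x_s)$ has law within a tiny distance of $\mu_1\times\mu_2$. By \eqref{eq:energy},
\[ \E\|\xi\|^2\le(1+o_\eps(1))\E(\phi_1\phi_2\psi^2)(p)+2e^{-4L}\le(1+o_\eps(1))\tau. \]

Next put $h=\phi_1\phi_2A\psi$. Then $\E\ip f\xi=\E Bh(p)$ and $\E h(p)\approx\tau$. Since $\tilde b_i\approx b_i$,
\[ \E(1-B)h(p)\approx\E(1-B)\,h(p+(z,z')). \]
For every $p$, inequality \eqref{eq:noincr} with $\psi'=\theta\psi$ gives
\[ 2\theta\E_{z,z'}h(p+(z,z'))\le2\tau+\theta^2\E_{z,z'}(\phi_1\phi_2\psi^2)(p+(z,z')). \]
So $\E(1-B)h(p)\le\tau\E(1-B)/\theta+\theta\tau=o_\eps(1)\tau$, and $\E\ip f\xi\ge(1-o_\eps(1))\tau$. The same calculation with $p=(u+x_t,v+a_t)$ and the same $B$ treats $f'$.
\end{proof}

\subsection{Counting Lines}

\begin{proof}[Proof of Theorem~\ref{thm:incr}]
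Keep $b_1$ as above and put $b_1'=\E_t\phi_2(v+a_t)$. Both are within $O(\sqrt\eps)$ of $1$ in $L^2$. Consider
\[ Z_1=2\ip f\xi-\|\xi\|^2,\quad Z_2=2\ip{f'}\xi-\|\xi\|^2,\quad Z_3=\E_{s,t}(\phi_1\phi_2W_\psi)(u+a_s,v+a_t). \]
Each has expectation at least $(1-o_\eps(1))\tau$. On the other hand,
\[ Z_1\le\|f\|^2\le(1+13\eps)\tau b_1^2+\cut(H_1),\qquad Z_3\le(1+\eps)\tau b_1b_1'+\cut(H_3), \]
and similarly for $Z_2$. By Lemma~\ref{lem:cuts}, $\E|Z_i-\tau|=o_\eps(1)\tau$.

By Markov's inequality, the following hold together with probability $1-o_\eps(1)$.
\begin{itemize}
\item The numbers $b_1$, $b_1'$ and $Z_i/\tau$ are all $1\pm o_\eps(1)$.
\item Each $\cut(H_i)$ is at most $e^{-L^5/4}$.
\item The bounds of Lemma~\ref{lem:majorant}, with $q=L^{16}$, fail for at most an $e^{-T/4}$ fraction of tuples.
\end{itemize}
Fix such an outcome. Give $I=\{s:u+a_s\in E_1\}$ and $J=\{t:v+a_t\in E_2\}$ their uniform measures.

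We apply Lemma~\ref{lem:sift} on $I$ with $\tau'=(1+14\eps)\tau$. Its second hypothesis follows from the bound on $\cut(H_1)$. For the first, restricting tuples to $I^q$ multiplies the exceptional fraction by at most $\exp(2L^{24})$, and the integrand is at most $\exp(2L^{26})$. Both factors are outweighed by $e^{-T/4}$. The same applies on $J$. Therefore
\[ \|\ip{r_s}{r_{s'}}\|_{L^\ell(I^2)},\ \|\ip{r_t'}{r_{t'}'}\|_{L^\ell(J^2)}\le(1+16\eps)\tau. \]

Let $\hat\xi=\xi/\|\xi\|$. Since $Z_1\le\ip f{\hat\xi}^2$, the mean of $\ip{r_s}{\hat\xi}$ over $I$ is at least $(1-o_\eps(1))\sqrt\tau$. Its second moment is at most $\|\E_{s\in I}r_s^{\otimes2}\|=\|\ip{r_s}{r_{s'}}\|_2\le(1+16\eps)\tau$. So there is a constant $\theta=o_\eps(1)$, with $\theta\ge16\eps$, such that
\[ I'=\{s\in I:\ip{r_s}{\hat\xi}\ge(1-\theta)\sqrt\tau\} \]
has measure at least $1-\theta$ in $I$, and likewise for the corresponding $J'\subseteq J$.

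The complement of $I'\times J'$ in $I\times J$ is a union of two rectangles. By the bound on $\cut(H_3)$, they contribute at most $o_\eps(1)\tau$ to $Z_3$. As $W_\psi\le A$, at least a $\tau/2$ fraction of the pairs in $I\times J$ lie in $I'\times J'$ and have $(u+a_s,v+a_t)\in A$. By Lemma~\ref{lem:positive}, pairs of $I'\times J'$ with $\ip{r_s}{r_t'}<\tau/2$ make up at most an $e^{-4L}$ fraction of $I\times J$. Hence
\[ \E_{s,t}(\phi_1\phi_2A)(u+a_s,v+a_t)\,\ip{r_s}{r_t'}\ge\tau^2/5. \]

Now average over all outcomes. For $s\ne t$, the variable $y=x+\Sigma-a_s-a_t$ is independent of $(u+a_s,v+a_t)$, and its law is within a tiny distance of $\beta_1$. We obtain $\E_{y\sim\beta_1}P(y)\ge\tau^2/7$, where
\[ P(y)=\E_{u\sim\mu_1,\,v\sim\mu_2}\phi_1(u)\phi_1(u+y)\phi_2(v)\phi_2(v+y)\,\partial_yA(u,v). \]
Let $P_0(y)$ be the same average without the factor $\partial_yA$. By \eqref{eq:pair}, $\E_yP_0(y)\le2$. The event $|y|\le R^{-1/2}R_{j+1}$ has negligible probability. So some $y$ outside it satisfies $P(y)\ge(\tau^2/30)(P_0(y)+1)$.

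Keep $\mu_1,\mu_2$ and replace $E_i$ by $\{z\in E_i:z+y\in E_i\}$. The new mass is $\sigma^2P_0(y)\ge\sigma^2\tau^2/30$, and the density of $\partial_yA$ is $P(y)/P_0(y)\ge\tau^2/30$. This is Case 2.
\end{proof}

\section{Uniformization}\label{sec:uniform}

The two sides of a structure may have different ambient measures. This allows us to make them spread one after the other.

\begin{lemma}\label{lem:uniform}
Suppose that $A$ has energy $\tau\ge e^{-L}$ in a structure of level $j\le T/2$ and mass $\sigma\ge e^{-L^8/2}$. Then it has energy at least $(1-\eps/4)\tau$ in a spread structure of level between $j$ and $j+L^{18}$ and mass at least $\sigma e^{-3L}$.
\end{lemma}
\begin{proof}
Fix an optimal $\psi$. The function $h(u)=\E_{v\sim\mu_2}\phi_2(v)W_\psi(u,v)$ is at most $1$ and has mean $\tau$ on $E_1$. Delete from $E_1$ every $u\in\Sg$ with $h(u)<(1-\eps/8)\tau$. At least an $\eps\tau/8$ fraction of its measure remains. Now $\psi$ witnesses energy at least $(1-\eps/8)\tau$ for \emph{every} choice of $\mu_1$ with $\mu_1(E_1)>0$.

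Suppose that some extension of the current frame, at most $L^9$ levels further on, has a translated Bohr measure giving $E_1$ measure more than $(1+\eps)\mu_1(E_1)$. Make this the new $\mu_1$ and move to that frame. Repeat while possible. There are $O(L^8)$ such moves.

Next treat $E_2$ in the same way: prune it using the new $\mu_1$, and then move $\mu_2$, this time looking only $10$ levels ahead. This uses $O(L^8)\le L^9-10$ levels. So the property obtained for $E_1$ still covers the $10$ levels after the final frame, and the structure is spread. The stated bounds on the energy, mass and level follow.
\end{proof}

\begin{proposition}\label{prop:step}
Suppose that $A$ has density $\alpha\ge e^{-L/3}$ in a structure of level $j\le T/3$ and mass $\sigma\ge e^{-L^8/3}$. Then there are $j'$ with $j<j'\le j+L^{20}$, and $y$ with $R^{-1/2}R_{j'}<|y|\le R_{j'}$, such that $\partial_yA$ has density at least $\alpha^4/40$ in a structure of level $j'$ and mass at least $\sigma^2e^{-L^7}$.
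\end{proposition}
\begin{proof}
The energy starts at $\alpha^2$ or more. Apply Lemma~\ref{lem:uniform} and Theorem~\ref{thm:incr} in turn. A round ending in Case 1 multiplies the energy by at least $1+\eps/2$, multiplies the mass by at least $e^{-3L^5}$, and uses at most $L^{18}+3$ levels. The energy never exceeds $1$, so there are $O(L)$ rounds, and all hypotheses remain valid. The last round ends in Case 2 with $\tau\ge(1-\eps/4)\alpha^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L=\lceil C_14^d\log(2/\delta)\rceil$ for a large constant $C_1$, and $N=R_0^3$. Then $\log(N^3)\le L^{1100}$. So for large $C$, the hypothesis gives $n\ge N^3$.

We first change the measure, as in \cite{Pol12}. Setting one random coordinate of a uniform word to a fixed letter changes its law by $O(n^{-1/2})$ in total variation. Hence planting any fixed word of length $N$ on $N$ random coordinates changes the law by $O(N/\sqrt n)$. Also, independent $u,v\sim\lambda_0$ encode a word of $[3]^N$ except with probability $O(R_0^2/N)$. By averaging, we can choose $N$ coordinates and fix the others so that the restriction $A_0\subseteq[3]^N$ of $A$ has measure at least $\delta/2$ under $\lambda_0\times\lambda_0$.

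Start from the structure $E_1=E_2=\Sg$, $\mu_1=\mu_2=\lambda_0$ at the frame $(\emptyset,0)$. Apply Proposition~\ref{prop:step} repeatedly, setting $A_i=\partial_{y_i}A_{i-1}$. By induction, for $i\le d$ the set $A_i$ has density at least $4(\delta/8)^{4^i}$ in a structure of mass at least $\exp(-(2^i-1)L^7)$ and level at most $iL^{20}$. These bounds keep the proposition applicable. So $A_d$ is nonempty, and $A$ contains a subspace with wildcard sets $y_1,\dots,y_d$.

The levels increase strictly, so $|y_i|>\sqrt R\,|y_{i+1}|$. The subset sums of the $|y_i|$ are therefore distinct, and the subspace is proper.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Take $L=\lceil C_14^r\log(2r)\rceil$ and $N=R_0^3$, and color $[4]^N$ with $r$ colors. For some color $c_0$, the set $A_0$ of words in $[3]^N$ of that color has density at least $1/(2r)$ in the initial structure.

Given $A_{i-1}$, let $y_i$ come from Proposition~\ref{prop:step}. Classify the points $(u,v)\in\partial_{y_i}A_{i-1}$ by the color of the word with $1$'s on $u$, $2$'s on $v$, $3$'s on $y_1+\dots+y_i$ and $0$'s elsewhere. Let $A_i$ be the densest class and $c_i$ its color. The densities satisfy $\alpha_i\ge\alpha_{i-1}^4/(40r)$, so $\alpha_i\ge(8r^2)^{-4^i}$. Thus the process continues until $i=r$.

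Choose $0\le i<i'\le r$ with $c_i=c_{i'}$. Let $(u,v)\in A_{i'}$ and $y=y_{i+1}+\dots+y_{i'}$. Consider the line with $1$'s on $u$, $2$'s on $v$, $3$'s on $y_1+\dots+y_i$, wildcard set $y$ and $0$'s elsewhere. Its points with wildcard letter $0$, $1$ or $2$ have color $c_i$, because $(u,v)$, $(u+y,v)$ and $(u,v+y)$ lie in $A_i$. Its fourth point has color $c_{i'}$. Hence $\HJ(4,r)\le N\le\exp(L^{1100})\le2^{2^{Cr}}$.
\end{proof}

\end{document}
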